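\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pf}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spr}{\operatorname{sp}}

\title{Recurrence of the Poincar\'e algorithm\\ with four coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the projective form of Poincar\'e's continued fraction algorithm, also called the Parry--Daniels map. With three coordinates it is totally dissipative. We prove that with four coordinates it is conservative, and that the chance of waiting more than $t$ steps for a return is $(\log t)^{-1+o(1)}$. The proof combines reversal of time with a martingale estimate for a walk whose increments have no mean.
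\end{abstract}

\section{Introduction}

Poincar\'e's algorithm~\cite{Po} sorts the coordinates of a positive vector and replaces them by their successive differences. Its projective form, studied by Daniels~\cite{Da} and Parry~\cite{Pa}, preserves an infinite measure, so recurrence is not automatic. With two coordinates it is a version of the Farey map and is conservative. With three it is not~\cite{S1}: almost every orbit tends to a vertex of the simplex, although the map is ergodic~\cite{No} and even exact~\cite{MN}.

The case of four coordinates has remained open. The criterion of Fougeron~\cite{Fo} does not cover it, and even ergodicity is recorded as an open question in~\cite[Sect.~6.5]{Me}. In this paper we prove that the map is conservative, and we find the rate of recurrence up to a power of $\log\log t$.

\paragraph{Outline of the proof.}
When the vector degenerates, its coordinates form two pairs which run Euclid's algorithm on different scales. The lag between the pairs changes by differences of partial quotients. These are symmetric, with probabilities of order $k^{-2}$, so the lag resembles a Cauchy walk, which is on the border of recurrence. Levin and \'Swi\c atek~\cite{LS} used a logarithmic supermartingale to show that dependent walks of this type oscillate. In Sect.~3 we use a quantitative variant of their technique, with a small power in place of the logarithm.

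Oscillation does not decide the question. Whenever one pair overtakes the other, the lag is multiplied by a random factor, and a bias in these factors could make the walk transient. We avoid computing them by using the stability of the matrices of the algorithm under transposition, see~\cite{Me} and also~\cite{It}. In Sect.~2 we show that a path to a distant state can be run backwards with no loss of probability. In Sect.~4 we glue paths to reversed paths, as in the usual lower bound for return probabilities of reversible chains.

\subsection{Main results}

\paragraph{Notations.}
We write a permutation as a list $\pi=(\pi1,\pi2,\pi3,\pi4)$ and identify it with the matrix $x\mapsto(x_{\pi1},\dots,x_{\pi4})$. Three permutations have names:
\[ I=(1,2,3,4),\qquad J=(4,3,2,1),\qquad \omega=(1,3,2,4). \]
For $x\in\RR_+^4$ with distinct coordinates, define $\pi=\pi(x)$ by $x_{\pi1}>x_{\pi2}>x_{\pi3}>x_{\pi4}$, and put
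\[ F(x)=(x_{\pi1}-x_{\pi2},\ x_{\pi2}-x_{\pi3},\ x_{\pi3}-x_{\pi4},\ x_{\pi4}). \]
Other authors list the same differences in other orders. Let $|\cdot|$ denote the sum of the entries of a vector or matrix. The \emph{Parry--Daniels map} is $T(x)=F(x)/|F(x)|$ on the simplex $\Delta=\{x\in\RR^4_+:|x|=1\}$. If $\lambda$ is normalized Lebesgue measure on $\Delta$, then $T$ preserves the infinite measure
\[ d\mu=\frac{d\lambda}{x_4(x_3+x_4)(x_2+x_3+x_4)}, \]
see~\cite{Da} and~\cite[Ch.~21]{S2}.

The letters $C,c$ denote positive absolute constants which may change from line to line. For a random variable $X\ge0$ and a number $a>0$, we write $X\preceq a$ if $X>Ka$ has probability at most $CK^{-c}$ for every $K\ge1$. Such bounds can be added and multiplied.

\paragraph{Statements.}

\begin{theo}\label{A}
The map $T$ is conservative and ergodic. That is, if $\lambda(E)>0$, then almost every orbit visits $E$ infinitely often.
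\end{theo}

This will follow from a quantitative statement. The set $D=\{x\in\Delta:x_1<x_2<x_3<x_4\}$ has finite $\mu$-measure. Put
\[ U(t)=\sum_{0\le s<t}\lambda(T^{-s}D),\qquad r(t)=\lambda\{x:T^sx\notin D\text{ for }0\le s<t\}. \]

\begin{theo}\label{B}
For all sufficiently large $t$,
\[ \frac{c\log t}{(\log\log t)^2}\le U(t)\le C\log t,\qquad
\frac{c}{\log t}\le r(t)\le\frac{C(\log\log t)^2}{\log t}. \]
\end{theo}

Theorem~\ref{A} and Hopf's ratio ergodic theorem give a statistical meaning to the invariant density.

\begin{coro}
Almost every orbit of $T$ is dense in $\Delta$. If $E,E'$ have finite positive $\mu$-measure, then for almost every $x$,
\[ \lim_{t\to\infty}\frac{\#\{s<t:T^sx\in E\}}{\#\{s<t:T^sx\in E'\}}=\frac{\mu(E)}{\mu(E')}. \]
\end{coro}

\section{Dual Dynamics}

\subsection{The chain of weights}

We describe Lebesgue measure by a Markov chain, in the manner of~\cite{Ke,AGY,Fo}. A \emph{state} is a vector $q$ with $0<q_1\le q_2\le q_3\le q_4$. Put $\Pi(q)=q_1q_2q_3q_4$, and call $\spr(q)=q_4/q_1$ the \emph{spread}. Let $\one=(1,1,1,1)$, and let $L$ be the matrix of partial sums, $(Lq)_i=q_1+\dots+q_i$.

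Permutations will be called \emph{letters}. The itinerary of $x$ is the sequence $\pi_t=\pi(F^{t-1}x)$, $t\ge1$. For a word $w=(\pi_1,\dots,\pi_t)$ put
\[ M_w=L\pi_t\cdots L\pi_1 . \]
The points whose itinerary begins with $w$ form the cone $M_w^{\top}\RR_+^4$, on which $x=M_w^{\top}F^t(x)$.

Under $\PP_q$, let the coordinates of $x$ be independent exponential variables with rates $q_i$. Under $\PP_\one$ the point $x/|x|$ has law $\lambda$. Since $\det M_w=\pm1$ and $q\cdot x=M_wq\cdot F^t(x)$,
\begin{equation}\label{prob}
\PP_q(w)=\Pi(q)/\Pi(M_wq).
\end{equation}
Moreover, given $w$, the point $F^t(x)$ has law $\PP_{Q(t)}$, where $Q(t)=M_wq$. Thus $Q(t)$ is a Markov chain on states. Each coordinate $Q_i$ is non-decreasing in time, and
\begin{equation}\label{growth}
Q_4(t)+Q_1(t)\le Q_4(t+1)\le4Q_4(t),\qquad
\frac{Q_4(t+1)}{Q_3(t+1)}\le1+\frac{Q_4(t)}{Q_3(t)} .
\end{equation}

Write $q\sim_K y$ if $y\le q\le Ky$ coordinatewise after a rescaling of $y$. This relation is symmetric. As $M_w$ is non-negative, (\ref{prob}) gives
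\begin{equation}\label{comp}
q\sim_Ky\quad\Longrightarrow\quad K^{-4}\PP_y(w)\le\PP_q(w)\le K^4\PP_y(w)\quad\text{for all }w.
\end{equation}

Let $G(q,t)$ be the $\PP_q$-expected number of letters $J$ among $\pi_1,\dots,\pi_t$. Then $U(t)=G(\one,t)$, and $r(t)$ is the $\PP_\one$-probability that there is no such letter.

\begin{lem}\label{renew}
If $\pi_t=J$, and $t\ge2$ or $q=\one$, then $\spr(Q(t))\le4$. Moreover, $G(q,t)\le CU(t)$ for all $q$ and $t\ge1$.
\end{lem}
\begin{proof}
The matrix $LJL$ has entries $\min(i,5-j)\in[1,4]$, and $L\one=(1,2,3,4)$. This gives the first claim. For the second, stop at the first $J$ after time $1$ and apply (\ref{comp}). We get $G(q,t)\le2+4^4U(t)$, and $U(t)\ge1/24$.
\end{proof}

\subsection{Reversal of time}

For a letter $\pi$ put $\pi^*=J\pi^{\top}J$, so that $J^*=J$ and $\omega^*=\omega$. For a word $w=(I,\pi_2,\dots,\pi_t)$ put $w^*=(I,\pi_t^*,\dots,\pi_2^*)$. This is an involution on the words beginning with $I$. Since $JL^{\top}J=L$,
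\begin{equation}\label{trans}
M_{w^*}=JM_w^{\top}J .
\end{equation}
For a state $y$ put $y^*=(1/y_4,1/y_3,1/y_2,1/y_1)$.

\begin{lem}\label{rev}
If $w$ begins with $I$ and $M_w\one\sim_Ky$, then $\PP_{y^*}(w^*)\ge K^{-4}\PP_\one(w)$.
\end{lem}
\begin{proof}
Put $Q=M_w\one$ and rescale $y$ so that $y\le Q\le Ky$. By (\ref{trans}),
\[ |M_{w^*}y^*|=\sum_i Q_i/y_i\le4K. \]
The inequality of arithmetic and geometric means gives $\Pi(M_{w^*}y^*)\le K^4$. Also $\Pi(y^*)\ge1/\Pi(Q)=\PP_\one(w)$. Now apply (\ref{prob}).
\end{proof}

\subsection{The Euclidean chain}

The analogue of $Q$ for two coordinates is a chain $B(t)$ on pairs $0<b_1\le b_2$. From $b$ it either \emph{holds}, going to $(b_1,b_1+b_2)$, or \emph{switches}, going to $(b_2,b_1+b_2)$. A sequence of $t$ moves has probability $b_1b_2/(B_1(t)B_2(t))$. We write $\Pf$ for probabilities concerning such chains. In particular,
\begin{equation}\label{hold}
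\Pf(\text{the first $n$ moves are holds})=\frac{b_2}{b_2+nb_1}.
\end{equation}
Call $b$ \emph{balanced} if $b_2\le2b_1$. The pair is balanced after every switch.

A \emph{run} starts at time $0$ or at a switch time, and ends just before the next switch time. Its \emph{base} is the constant value of $B_1$ on it. The bases satisfy $\beta_{i+2}\ge\beta_{i+1}+\beta_i\ge2\beta_i$. If a run starts from a balanced pair, then its length $a$ satisfies $\Pf(a>n)\le2/n$, conditionally on the past. So the conditional expectation of $a^{2/3}$ is bounded.

\begin{lem}\label{euclid}
Let $B(0)=b$ and $R\ge b_2$, and let $t_R$ be the first time at which $B_1>R$. Then $\max_{t<t_R}B_2(t)\preceq R$. If $b$ is balanced, then also
\[ \sum_{t\ge0}\frac1{B_1(t)}\preceq\frac1{b_1},\qquad \sum_{t\le t_R}B_2(t)\preceq R. \]
\end{lem}
\begin{proof}
By (\ref{hold}), $B_2$ exceeds $KR$ in the first run with probability at most $1/K$, and in a later run of base $\beta$ with conditional probability at most $2\beta/(KR)$. The bases not exceeding $R$ have sum at most $4R$. This proves the first claim.

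Let $a_i$ be the lengths of the runs. The two sums are at most
\[ \sum_i a_i/\beta_i\qquad\text{and}\qquad\sum_{\beta_i\le R}(a_i+1)(a_i+2)\beta_i . \]
The cube root is subadditive and the bases grow geometrically. So the cube roots of these sums have expectations at most $Cb_1^{-1/3}$ and $CR^{1/3}$. Apply Markov's inequality.
\end{proof}

\begin{lem}\label{gauss}
Let $b$ be balanced, let $S_n$ be the time of the $n$-th switch, and put $\ell_n=\log(B_1(S_n)/b_1)$. With an absolute constant $\gamma>0$,
\[ |S_n-n\log_2n|\preceq n,\qquad |\ell_n-\gamma n|\preceq\sqrt n . \]
For every $K$, the probability that $S_n>n\log_2n+Kn$ is bounded away from zero for large $n$, uniformly in $b$.
\end{lem}
\begin{proof}
Write $b_2/b_1=1+y$. The first run has length $a\ge k$ with probability $(1+y)/(k+y)$. It multiplies the base by $a+y$ and replaces $y$ by $1/(a+y)$. By the Brod\'en--Borel--L\'evy formula~\cite[Ch.~1]{IK}, the lengths of the runs are therefore the partial quotients of a random number $\xi\in(0,1)$ with density $(1+y)/(1+y\xi)^2\in[1/2,2]$. The ratio $B_1(S_n)/b_1$ lies between the $n$-th denominator of $\xi$ and twice that denominator.

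It suffices, then, to treat Gauss measure, for which we use three classical facts, see~\cite[Chs.~1 and~3]{IK} and~\cite{Le}.
\begin{itemize}
\item The partial quotients are stationary and exponentially $\psi$-mixing.
\item The logarithm of the $n$-th denominator has mean $\gamma n+O(1)$ and variance $O(n)$.
\item $S_n/n-\log_2n$ converges in law to a non-degenerate stable law of index $1$, whose support is unbounded above.
\end{itemize}
The last two facts give the last two claims. For the first claim, some partial quotient among the first $n$ exceeds $Kn$ with probability at most $C/K$. The sum of those not exceeding $Kn$ has mean $n\log_2(Kn)+O(n)$ and, by $\psi$-mixing, variance at most $CKn^2$. Apply Chebyshev's inequality.
\end{proof}

The next lemma moves a balanced middle pair upwards while the first weight stays behind.

\begin{lem}\label{pass}
There is $C_0$ with the following property. Let $q$ be a state with $q_3\le2q_2$, and let $R\ge q_4$. With $\PP_q$-probability at least $cq_4/R$, there is a time $t\ge1$ such that
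\[ \pi_1,\dots,\pi_t\in\{I,\omega\},\qquad\pi_t=\omega,\qquad R\le Q_2(t)\le Q_4(t)\le C_0R. \]
\end{lem}
\begin{proof}
Read $I$ as a hold and $\omega$ as a switch of the chain $B$ started at $(q_2,q_3)$. Along such a word $Q_1=q_1$. At each step the pair $(Q_2,Q_3)$ makes the same move as $B$, and then $q_1$ is added to both coordinates. By induction,
\[ B(s)\le(Q_2(s),Q_3(s))\le\Lambda_sB(s),\qquad \Lambda_s=1+\sum_{i=1}^s\frac{q_1}{B_1(i)} . \]
Take $t=t_R$, which is a switch time. Then $Q_2(t)\ge R$ and
\[ Q_4(t)=q_4+\sum_{s=1}^tQ_3(s)\le R+\Lambda_t\sum_{s\le t}B_2(s). \]
By Lemma~\ref{euclid}, the words for which $\Lambda_t\le C$ and $Q_4(t)\le C_0R$ have total $\Pf$-probability at least $1/2$. For each of them (\ref{prob}) gives $\PP_q(w)\ge\Lambda_t^{-2}(q_4/Q_4(t))\Pf(w)$.
\end{proof}

\section{Drift Estimates}

\subsection{A martingale estimate}

\begin{lem}\label{mart}
Let $Z_0\le Z_1\le\cdots$ be positive and adapted to a filtration $(\mathcal G_i)$, with $Z_0$ constant, and let $E_i\in\mathcal G_i$ for $i\geq1$. Suppose that, conditionally on $\mathcal G_{i-1}$, we have $Z_i\preceq Z_{i-1}$ and $E_i$ has probability at least $p$, where $p>0$ is absolute. Then the first index $\nu$ for which $E_\nu$ occurs is almost surely finite, and $Z_\nu\preceq Z_0$.
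\end{lem}
\begin{proof}
Finiteness is clear. The tail bound gives an absolute $\varepsilon>0$ such that $\EE((Z_i/Z_{i-1})^\varepsilon\mid\mathcal G_{i-1})\le1+p/2$. As $Z_i\ge Z_{i-1}$,
\[ \EE\big(Z_i^\varepsilon(2-1_{E_i})\mid\mathcal G_{i-1}\big)\le(2+p)Z_{i-1}^\varepsilon-pZ_{i-1}^\varepsilon=2Z_{i-1}^\varepsilon . \]
Hence $Z_{\min(i,\nu)}^\varepsilon(1+1_{\{\nu>i\}})$ is a supermartingale, and $\EE Z_\nu^\varepsilon\le2Z_0^\varepsilon$.
\end{proof}

\subsection{Two independent pairs}

Fix a state $q$ and put $N=\spr(q)$. Let $A$ and $B$ be independent Euclidean chains started at $(q_1,q_2)$ and $(q_3,q_4)$. Let $\tau$ be the first time at which $A_2\ge B_1$.

\begin{lem}\label{cross}
We have $\tau\preceq N\log2N$ and $\max_{t\le\tau}B_2(t)/B_1(t)\preceq N$.
\end{lem}
\begin{proof}
We reveal the chains in stages. After each stage, $A$ is known up to one of its switch times $s$, and $B$ up to one of its switch times $s'$. Given this information, the chains continue independently from balanced pairs. The \emph{size} of the stage is the least integer $Z$ which is at least the previous size and at least a large absolute constant $Z_*$, and for which
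\[ s-s'\le Z,\qquad \log\frac{B_1(s')}{A_1(s)}\le\sqrt Z,\qquad s'\le Z\log Z,\qquad \max_{t\le s'}\frac{B_2(t)}{B_1(t)}\le Z. \]
The stage \emph{succeeds} if $s\le s'$ and $A_1(s)\ge B_1(s')$. In that case $\tau\le s'$.

The initial stage reveals the first run of each chain. By (\ref{hold}), $s,s'\preceq N$. Also $B_1(s')/A_1(s)\le N(1+s')$, and $B_2/B_1\le N+s'$ up to time $s'$. So the initial size is $\preceq N$.

After a stage of size $Z$, reveal $Z$ further runs of $B$ and $Z'=Z+\lceil Z^{2/3}\rceil$ further runs of $A$. In the notation of Lemma~\ref{gauss}, the new values of $s-s'$ and $\log(B_1(s')/A_1(s))$ are at most
\begin{equation}\label{lags}
Z+S^A_{Z'}-S^B_Z\qquad\text{and}\qquad\sqrt Z+\ell^B_Z-\ell^A_{Z'} .
\end{equation}
The main terms of $S^A_{Z'}$ and $S^B_Z$ cancel, because $Z'\log_2Z'=Z\log_2Z+O(Z)$. Thus the positive parts of the quantities (\ref{lags}) are $\preceq Z$ and $\preceq\sqrt Z$. Moreover, $S_Z^B\preceq Z\log Z$, and the longest new run of $B$ has length $\preceq Z$. Hence the new size is $\preceq Z$.

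Choose $K$ so that $S^A_{Z'}\le Z\log_2Z+KZ$ with probability at least $1/2$. Independently, $S_Z^B>Z\log_2Z+(K+1)Z$ with probability at least $c$, if $Z_*$ is large. So the first quantity in (\ref{lags}) is negative with probability at least $c/2$. The second is negative with probability tending to $1$ as $Z\to\infty$, since $Z'-Z\ge Z^{2/3}$. For large $Z_*$, each stage therefore succeeds with conditional probability bounded below.

By Lemma~\ref{mart}, applied conditionally on the initial stage, the size at the first subsequent success is $\preceq N$. Both claims follow.
\end{proof}

The chance that the two pairs interact at time $t$ will be bounded by
\[ h(t)=4A_2(t)/B_1(t). \]
Let $t_0$ be the first switch time of $A$.

\begin{lem}\label{hazard}
For $K\ge2$, each of the sums
\[ X=\sum_{t_0\le t\le\tau}h(t)1_{\{B_1(t)>KA_1(t)\}},\qquad X'=\sum_{t<t_0}h(t)1_{\{B_2(t)>Kq_4\}} \]
exceeds $K^{-1/4}$ with probability at most $CK^{-c}$. If $q_4\le2q_3$, then $\sum_{t<t_0}h(t)\preceq q_2/q_3$.
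\end{lem}
\begin{proof}
For an integer $d\ge1$, let $n_d$ count the switch times $s\le\tau$ of $A$ at which $B_1(s)\le2^dA_1(s)$. We first show that $\EE n_d\le Cd^4$.

Start at such a time $s$. The square root of the total length of the next $2d$ runs of $A$ has expectation at most $Cd$. So with probability at least $1/2$ these runs take at most $m=\lceil Cd^2\rceil$ steps, and after them $A_1\ge B_1(s)$. Independently, $B$ holds for $m$ steps with probability at least $1/(m+1)$. Hence $\tau\le s+m$ with conditional probability at least $1/(2m+2)$. Cover the times counted by $n_d$ successively by intervals $[s,s+m]$. The expected number of intervals is $O(m)$, and so $\EE n_d\le Cm^2\le Cd^4$.

A run of $A$ of length $a$ which starts at a switch time $s$ contributes to $X$ at most
\[ \frac{4a(a+1)}{\max(K,B_1(s)/A_1(s))}. \]
Taking cube roots and conditioning at the start of each run, we get
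\[ \EE X^{1/3}\le C\sum_{d\ge\log_2K}2^{-d/3}\,\EE n_d\le CK^{-1/4}. \]
Markov's inequality gives the claim for $X$.

By (\ref{hold}), $\max_{t<t_0}A_2(t)\preceq q_2$. Together with Lemma~\ref{euclid}, this gives the last claim. For $X'$, put $R=\sqrt K\,q_4$. By Lemma~\ref{euclid}, outside an event of probability $CK^{-c}$, no time before $t_R$ contributes to $X'$. The pair $B(t_R)$ is balanced, so $\sum_{t\ge t_R}1/B_1(t)\preceq1/R$. The remaining contribution to $X'$ is thus $\preceq q_2/R\le K^{-1/2}$.
\end{proof}

\subsection{Collisions}

We return to the chain $Q$. The following proposition finds a time at which the lower pair has caught up with the third weight.

\begin{prop}\label{coll}
There is $K_1\ge2$ with the following property. For every state $q$, with $N=\spr(q)$, there is a stopping time $\rho\ge1$ such that, $\PP_q$-almost surely,
\begin{equation}\label{good}
Q_3(\rho)\le K_1Q_1(\rho),\qquad \spr(Q(\rho))\le K_1\rho,
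\end{equation}
and such that
\begin{equation}\label{cost}
\spr(Q(\rho))\preceq N,\qquad\rho\preceq N\log2N .
\end{equation}
\end{prop}

\begin{lem}\label{attempt}
There are $K_0$ and $K_1\ge2$ such that for every state $q$ there is a stopping time $\rho\ge1$ satisfying (\ref{cost}) and the following.
\begin{enumerate}
\item[(a)] With probability at least $c$, we have $Q_3(\rho)\le2Q_2(\rho)$.
\item[(b)] If $q_3\ge K_0q_2$ and $q_4\le2q_3$, then (\ref{good}) holds with probability at least $c$.
\end{enumerate}
\end{lem}
\begin{proof}
Call a letter \emph{split} if it preserves $\{1,2\}$. The four split letters correspond to the four joint moves of $A$ and $B$. Along a split word $w$ we have $(Q_1,Q_2)=A$ and $(Q_3,Q_4)\ge B$. By (\ref{prob}),
\begin{equation}\label{dom}
\PP_q(w)=W\,\Pf(w),\qquad W=\frac{B_1B_2}{Q_3Q_4}\le1 .
\end{equation}
Let $\eta$ be the first time $t\ge0$ such that $t=\tau$ or $\pi_{t+1}$ is not split. Then $\rho=\eta+1$ is a stopping time.

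\emph{Comparison with independent pairs.} Let $E$ be a property of split words. Summing (\ref{dom}) over the minimal words with the property in question gives
\begin{gather}
\PP_q(E\text{ holds at some }t\le\eta)\le\Pf(E\text{ holds at some }t\le\tau),\label{T1}\\
\PP_q(W<1/K\text{ at some }t\le\eta)\le1/K.\label{T2}
\end{gather}
In particular, $\rho\preceq N\log2N$ by Lemma~\ref{cross}.

A letter fails to be split only if $x_j>x_i$ for some $i\le2<j$. From a state $Q$, this has probability at most $4Q_2/Q_3\le h$. Also $h(\tau)\ge1$. So for every split word $w$ of length $t\le\tau$ we have $\PP_q(w,\ \eta=t)\le h(t)\Pf(w)$. It follows that for $\delta>0$,
\begin{equation}\label{T3}
\PP_q(E\text{ holds at }\eta)\le\delta+\Pf\Big(\sum_{t\le\tau}h(t)1_E(t)>\delta\Big).
\end{equation}
Indeed, the words along which the partial sum is at most $\delta$ contribute at most $\delta$, and (\ref{T1}) covers the others.

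\emph{The spread.} Apply (\ref{T1})--(\ref{T3}) with Lemmas~\ref{cross} and~\ref{hazard}. Outside an event of probability $CK^{-c}$, the following hold at time $\eta$:
\[ W\ge1/K,\qquad B_2\le KNB_1,\qquad
\begin{cases}B_1\le KA_1&\text{if }\eta\ge t_0,\\ B_2\le Kq_4&\text{if }\eta<t_0.\end{cases} \]
As $Q_4\le B_2/W$, we get $\spr(Q(\eta))\le K^3N$ in either case. The last step multiplies the spread by at most $4$. This proves (\ref{cost}).

\emph{The last letter.} From a state $Q$, the next letter has the form $(\cdot,\cdot,2,4)$ with probability
\[ \frac{Q_4}{|Q|}\cdot\frac{Q_2}{Q_1+Q_2+Q_3}\ge\frac{Q_2}{12Q_3}. \]
Such a letter is not split. Condition on $\eta$ and on the word up to $\eta$. If $\eta<\tau$, then $\pi_\rho$ has this form with probability at least $1/48$. If $\eta=\tau$, the probability is at least $W/12$, since then $Q_2\ge B_1$. When $\pi_\rho$ has this form,
\[ Q_3(\rho)\le2Q_2(\rho),\qquad Q_3(\rho)\le3Q_3(\eta). \]
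Now (a) follows from (\ref{T2}) with $K=2$.

For (b), choose $K_0$ so large that $\PP_q(\eta<t_0)\le1/4$. This is possible by (\ref{T3}) and the last claim of Lemma~\ref{hazard}. For a large absolute $K$, with probability at least $1/2$ we then have $B_1\le KA_1$ and $W\ge1/K$ at time $\eta$. Also $B_2(\eta)\le(\eta+2)B_1(\eta)$, since $B(0)$ is balanced. So at that time
\[ Q_3\le K^2Q_1,\qquad Q_4\le K^2(\eta+2)Q_1. \]
A last letter of the above form gives (\ref{good}) with $K_1=8K^2$.
\end{proof}

\paragraph{Proof of Proposition~\ref{coll}.}
We repeat a cycle consisting of three parts. In the first and the third, we run the chain until the stopping time of Lemma~\ref{attempt}. In the second, starting from a state $q'$, we run it until
\begin{equation}\label{sep}
Q_3\ge K_0Q_2\quad\text{and}\quad Q_4\le2Q_3,
\end{equation}
or until $Q_4>C_1q_4'$, where $C_1$ is chosen below. By (\ref{growth}), the second part multiplies the spread by at most $4C_1$ and lasts at most $C_1\spr(q')+1$ steps. So a whole cycle satisfies (\ref{cost}).

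With probability at least $c$, the first part ends with $q_3'\le2q_2'$. Lemma~\ref{pass} with $R=q_4'$ then leads, with probability at least $c$, to a state $y$ with $q_4'\le y_2\le y_4\le C_0q_4'$. From $y$, repeat the letter $(1,2,4,3)$ $n$ times. By (\ref{prob}) and (\ref{growth}), this has probability at least $(4^nC_0)^{-3}$. Afterwards
\[ Q_2\le(n+1)y_2,\qquad Q_3\ge2^{\lfloor n/2\rfloor}y_3,\qquad Q_4\le2Q_3. \]
Fix $n$ so that these inequalities imply (\ref{sep}), and put $C_1=4^nC_0$. By Lemma~\ref{attempt}(b), every cycle then ends with (\ref{good}) with conditional probability at least $c$.

Put $Z_0=N$. Let $Z_i\ge Z_{i-1}$ be the least number such that, at the end of the $i$-th cycle, the spread is at most $Z_i$ and the total elapsed time is at most $Z_i\log2Z_i$. Conditionally on the past, $Z_i\preceq Z_{i-1}$. Let $\rho$ be the end of the first cycle at which (\ref{good}) holds. Lemma~\ref{mart} gives (\ref{cost}). \qed

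\section{Main results: Proofs}

\paragraph{The lower bound for $U$.}
For $k\ge0$ put $y^k=(1,1,1,2^k)$ and
\[ Y_k=\{q:\ q_3\le K_1q_1,\ 2^k\le\spr(q)<2^{k+1}\}. \]
Every $q\in Y_k$ satisfies $q\sim_{K_1}y^k$. Let $\PP'$ be $\PP_\one$ conditioned on $(\pi_1,\pi_2)=(I,J)$. Let $v_k(s)$ be the $\PP'$-expected number of visits to $Y_k$ at times in $[2,s]$.

If $w$ begins with $(I,J)$, then $w^*$ ends with $J$. Summing Lemma~\ref{rev} over the words counted by $v_k(s)$, we obtain
\begin{equation}\label{dual}
G((y^k)^*,s)\ge c\,v_k(s).
\end{equation}
Apply Lemma~\ref{pass} to $y^k$ with $R=2^k$. With probability at least $c$, the chain reaches a state $\sim_{C_0}(y^k)^*$. By (\ref{growth}), this takes at most $C_02^k$ steps. Hence (\ref{comp}) and (\ref{dual}) give
\begin{equation}\label{back}
G(q,\lfloor C_02^k\rfloor+s)\ge c\,v_k(s)\qquad\text{for }q\in Y_k .
\end{equation}

Let $t$ be large and put $n=\lfloor\log_2t\rfloor$. We may assume that $U(t)\le n$, since otherwise the bound holds. By (\ref{dual}) and Lemma~\ref{renew},
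\begin{equation}\label{few}
\sum_{k\le n}v_k(t)\le Cn^2 .
\end{equation}

Under $\PP'$, apply Proposition~\ref{coll} repeatedly, starting at time $\rho_0=2$, when the spread is at most $4$. This gives stopping times $\rho_1<\rho_2<\cdots$ with $Q(\rho_i)\in Y_{k_i}$ and $\rho_i\ge2^{k_i}/K_1$. Put $k_0=2$. By (\ref{cost}), with probability at least $3/4$, for all $1\le i\le n^3$,
\begin{equation}\label{steps}
k_i\le k_{i-1}+C\log n,\qquad\rho_i-\rho_{i-1}\le n^C(k_{i-1}+2)2^{k_{i-1}} .
\end{equation}

Let $m=\lceil C'\log n\rceil$, with $C'$ a sufficiently large absolute constant. Fix an integer $j\in[2m,n/2]$, and let $i$ be the first index with $k_i\ge j$, or $i=\infty$ if there is none. When (\ref{steps}) holds,
\[ \rho_{\min(i,n^3)}\le2^{j+m}\le t. \]
If also $i>n^3$, then the chain visits $\bigcup_{k<j}Y_k$ at least $n^3$ times by time $t$. By (\ref{few}), this has probability $O(1/n)$. Therefore the numbers
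\[ p_k=\PP'(i<\infty,\ k_i=k,\ \rho_i\le2^{j+m}) \]
satisfy $\sum_{k=j}^{j+m}p_k\ge1/2$.

Clearly $v_k(2^{j+m})\ge p_k$. Apply (\ref{back}) at time $\rho_i$. The expected number of letters $J$ at times in the interval
\[ \big(2^j/K_1,\ (C_0+2)2^{j+m}\big] \]
is then at least
\[ c\sum_{k=j}^{j+m}p_k^2\ge\frac{c}{4(m+1)} . \]
The same holds under $\PP_\one$, with another $c$. Let $j$ run through the multiples of $2m$ in $[2m,n/2]$. For large $t$, the corresponding intervals are disjoint and lie in $[1,t]$. Hence $U(t)\ge cn/m^2$, as required.

\paragraph{The upper bound for $U$.}
Call a word a \emph{loop} if it begins with $(I,J)$, ends with $J$, and has length at most $t+2$. By Lemma~\ref{renew} and (\ref{comp}),
\[ U(t)\le C\sum_{w\text{ loop}}\PP_\one(w). \]
For a loop, $M_w\one$ has spread at most $4$, so $\PP_\one(w)$ is comparable to $|M_w|^{-4}$. The word $w^*$ is also a loop, and by (\ref{trans}) it has comparable probability.

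A position $j$ in a word is a \emph{mark} if $\pi_{j-1}=\pi_j=\pi_{j+1}=\omega$. Its \emph{height} is $\spr(Q(j-1))$, for the chain started at $\one$. Let $H(w)$ be the largest height of a mark in $w$, or $0$ if there is none. By symmetry, it suffices to sum over loops with $H(w^*)\le H(w)$.

After a letter $\omega$ we have $Q_3\le2Q_2$, and by (\ref{prob}) another $\omega$ follows with probability at least $1/36$. Likewise, each $J$ is followed by $\omega\omega\omega$ with probability at least $c$. The expected number of letters $J$ before the first mark is therefore bounded, and loops without marks contribute at most $C$.

Cut a loop $w=(\pi_1,\dots,\pi_s)$ at a mark $j$, and put
\[ w_1=(\pi_1,\dots,\pi_{j-1}),\quad w_2=(I,\pi_s^*,\dots,\pi_{j+1}^*),\quad y=M_{w_1}\one,\quad z=M_{w_2}\one . \]
Both words end with $\omega$, and together they determine $w$. The word $w_2\omega\omega$ is a prefix of $w^*$, so $\spr(z)$ is the height of a mark of $w^*$. By (\ref{trans}), $M_w=JM_{w_2}^{\top}J\omega M_{w_1}$. Hence $|M_w|$ is the sum of the four numbers
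\[ e_1=y_1z_4,\qquad e_2=y_2z_2,\qquad e_3=y_3z_3,\qquad e_4=y_4z_1, \]
and
\begin{equation}\label{cut}
\PP_\one(w)\le C\,\PP_\one(w_1)\PP_\one(w_2)\,\kappa,\qquad\kappa=\frac{e_1e_2e_3e_4}{(e_1+e_2+e_3+e_4)^4}.
\end{equation}
Put $\phi(u)=\min(u,1/u)$. Since $y_4/y_2$ and $z_4/z_2$ are at most $Ct$ by (\ref{growth}), we have the two bounds
\begin{equation}\label{kappa}
\kappa\le\frac{e_1}{e_2}\le\frac{Ct^2}{\spr(y)},\qquad
\kappa\le\frac{e_1}{e_4}\,\phi\Big(\frac{e_2}{e_4}\Big)=\frac{\spr(z)}{\spr(y)}\,\phi\Big(\frac{y_2z_2}{y_4z_1}\Big).
\end{equation}
The probabilities of all non-empty words of length at most $t+2$ add up to $t+2$. By the first bound, loops with $H(w)\ge t^4$ therefore contribute at most $C$.

It remains to show that, for each $\ell=1,2,4,\dots$, the loops with
\[ \ell\le H(w)<2\ell,\qquad H(w^*)<2\ell \]
contribute at most $C$. Cut such a loop at its first mark of height at least $\ell$. None of the resulting words $w_1\omega\omega$ is a proper prefix of another, so $\sum\PP_\one(w_1)\le36^2$.

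Fix $w_1$. Along an infinite itinerary, let $\theta$ be the first time at which the word read so far has $H\ge2\ell$. Let $E_s$ be the event that $s<\theta<\infty$ and $\pi_{s+1},\dots,\pi_\theta\in\{I,\omega\}$. Every possible $w_2$ satisfies $H(w_2)<2\ell$ and $\spr(z)<2\ell$. Apply Lemma~\ref{pass} to $z$ with $R=2\ell z_1$, and append $\omega\omega$. This produces a mark of height at least $2\ell$. So if $w_2$ has length $s$, then
\[ \PP_\one(E_s\mid w_2)\ge c\,\spr(z)/\ell . \]
Since $\spr(y)\ge\ell$, the second bound in (\ref{kappa}) gives
\[ \sum_{w_2}\PP_\one(w_2)\,\kappa\le C\,\EE_\one\sum_{s:\,\pi_s=\omega}1_{E_s}\,\phi\Big(\frac{y_2Q_2(s)}{y_4Q_1(s)}\Big). \]
Along any itinerary, the times $s$ for which $E_s$ occurs form an interval on which $Q_1$ is constant. Meanwhile $Q_2$ at least doubles with every two letters $\omega$. The sum under the expectation is thus at most $C$, and (\ref{cut}) gives the claim.

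There are $O(\log t)$ values of $\ell$ below $t^4$. Hence $U(t)\le C\log t$.

\paragraph{Waiting times: Theorem~\ref{B}.}
Put $u_s=\PP_\one(\pi_s=J)$. By Lemma~\ref{renew} and (\ref{comp}), the probability that the last $J$ up to time $t'$ occurs at time $s$ is within a factor $4^4$ of $u_s\,r(t'-s)$. With $t'=t$ this gives $r(t)U(t)\le4^4$, and the upper bound for $r(t)$ follows.

For the lower bound, divide $(t^2,2t^2]$ into $t$ intervals of length $t$. On one of them, say $(t'-t,t']$, the sum of the $u_s$ is at most $U(2t^2)/t$. Decomposing according to the last $J$ up to time $t'$, we get
\[ 1\le r(t)\big(1+4^4U(2t^2)\big)+U(2t^2)/t . \]
Since $U(2t^2)\le C\log t$, it follows that $r(t)\ge c/\log t$ for large $t$. This proves Theorem~\ref{B}.

\paragraph{Recurrence: Theorem~\ref{A}.}
Since $r(t)\to0$, the letter $J$ occurs almost surely under $\PP_\one$. By (\ref{comp}) the same is true under every $\PP_q$. The Markov property shows that it occurs infinitely often.

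Along almost every itinerary, $M_w$ therefore contains arbitrarily many disjoint factors $LJL$. This matrix is positive. By Birkhoff's theorem, its transpose maps $\RR_+^4$ to a cone of finite diameter in Hilbert's projective metric and contracts that metric by a fixed factor. The other factors do not expand the metric. So the cones $M_w^{\top}\RR_+^4$ shrink to a ray, and the letters generate the Borel $\sigma$-algebra of $\Delta$ modulo null sets.

Under $\PP_q$, the point $x/|x|$ has density $\Pi(q)/(q\cdot x)^4$ with respect to $\lambda$. This density is at least $4^{-4}$ when $\spr(q)\le4$. Let $\lambda(E)>0$, and let $V_s$ be the set of points which visit $E$ at some time at least $s$. Whenever $t\ge s$ and $\pi_t=J$,
\[ \lambda(V_s\mid\pi_1,\dots,\pi_t)\ge4^{-4}\lambda(E). \]
The left side converges almost surely to the indicator of $V_s$. Hence $\lambda(V_s)=1$ for every $s$, which proves Theorem~\ref{A}.

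\medskip
We have not determined whether the factors $(\log\log t)^2$ in Theorem~\ref{B} can be removed. They arise only from the union bound (\ref{steps}), which locates a collision within $O(\log\log t)$ dyadic scales.

\end{document}
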